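\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\hd}{\mathrm{hd}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\asdim}{\operatorname{as-dim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Eu}{\underline{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
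\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{BC}{Burghelea Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Burghelea conjecture, asymptotic dimension\\ and finiteness properties of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the rational cohomological dimension of a group of type $\FP_\infty$ is at most its asymptotic dimension. This settles a conjecture of Engel and Marcinkowski for such groups. The same method shows that being of type $\FP$ over $\IQ$ is a quasi-isometry invariant.

In any group of finite asymptotic dimension or finite rational homological dimension, we prove the Burghelea conjecture at all elements whose centralizer is of type $\FP_\infty$. We deduce that groups with a finite classifying space have finitely generated centre. A second argument proves the Burghelea conjecture for all residually finite groups of finite virtual cohomological dimension.
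\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a countable group and let $g\in G$ have infinite order. We write $C_g$ for the centralizer of $g$ and $N_g=C_g/\langle g\rangle$ for the reduced centralizer. In Burghelea's computation \cite{burghelea} of the periodic cyclic homology of $\IC G$, the conjugacy class of $g$ contributes the term
\[
T^G_\ast(g;\IC)=\varprojlim\big(\cdots\to H_{\ast+2n}(N_g;\IC)\to H_{\ast+2n-2}(N_g;\IC)\to\cdots\big).
\]
The maps are cap products with the Euler class of the central extension $C_g\to N_g$.

\begin{BC}
The conjecture \emph{holds at $g$} if $T^G_\ast(g;\IC)=0$. It \emph{holds for $G$} if it holds at all elements of infinite order.
\end{BC}

Burghelea predicted this for groups with a finite classifying space. It fails for some groups of type $F_\infty$ \cite{EM}. Engel and Marcinkowski \cite{EM} proposed that it holds for groups of finite asymptotic dimension, and reduced this to two statements.

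\begin{conjA}
If $\asdim(G)<\infty$, then $\hd_\IQ(G)<\infty$.
\end{conjA}

\begin{conjB}
If $\asdim(G)<\infty$, then $\asdim(N_g)<\infty$.
\end{conjB}

Their main theorems verify these statements and the Burghelea conjecture for a list of geometrically defined classes, using the structure of centralizers in each class. The results below assume no such structure. The first one proves Conjecture~A for all groups of type $\FP_\infty(\IQ)$, with the optimal bound.

\begin{thmA}
Let $G$ be a group of type $\FP_{d+1}(\IQ)$. Assume that $\asdim(G)\le d$, or that $G$ embeds coarsely into a countable group of rational homological dimension at most $d$. Then $\cd_\IQ(G)\le d$.
\end{thmA}

The inequalities $\cd_\IQ(G)\le\asdim(G)$ and, for a coarse embedding $G\to G'$, $\cd_\IQ(G)\le\cd_\IQ(G')$ were known under hypotheses which include $\cd_\IQ(G)<\infty$ or amenability; see Remark~\ref{rem:knowndim}. The point of Theorem~A is that it proves this finiteness. It implies that type $\FP(\IQ)$ is a quasi-isometry invariant (Corollary~\ref{cor:qi}).

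Our second result bypasses Conjecture~B.

\begin{thmB}
Let $G$ have finite asymptotic dimension or finite rational homological dimension, and let $g\in G$ have infinite order. If $C_g$ is of type $\FP_\infty(\IQ)$, then $\cd_\IQ(N_g)<\infty$. In particular, the Burghelea conjecture holds at $g$.
\end{thmB}

Thus Burghelea's original conjecture is true at all central elements. We deduce that the centre of a group with a finite classifying space is finitely generated (Corollary~\ref{cor:centre}). To our knowledge this is new even for fundamental groups of closed aspherical manifolds.

The third result makes no finiteness assumption on centralizers.

\begin{thmC}
Let $g\in G$ have infinite order, and assume one of the following.
\begin{enumerate}
\item $G$ has a finite-dimensional classifying space $\Eu G$ for proper actions, and there is a prime power which is not the order of an element of $N_g$.
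\item $G$ is of type $\FP_\infty$ and has finite asymptotic dimension, and there are infinitely many primes $p$ such that $g$ has no $p$-th root.
\end{enumerate}
Then $\hd_\IQ(N_g)<\infty$, and the Burghelea conjecture holds at $g$.
\end{thmC}

It follows that every residually finite group of finite virtual cohomological dimension satisfies the Burghelea conjecture (Corollary~\ref{cor:rf}).

We do not prove Burghelea's original conjecture in full. What we show is that if it fails at $g$, then $g$ has roots of every prime power order and $C_g$ is not of type $\FP_\infty(\IQ)$. Conjecture~B remains open, and so does Conjecture~A for groups without finiteness properties.

Theorems A and B rest on a criterion for a finitely generated $\IQ G$-module to be projective (Theorem~\ref{thm:module}). Its geometric input is an equivariant chain map which annihilates all long paths in a Cayley graph (Theorem~\ref{thm:paths}). The latter is a version, for arbitrary coefficient modules, of the sparse-chain vanishing theorem in OpenAI's proof of the Bass conjecture \cite{openai}. We give a complete proof by a different method; Remark~\ref{rem:credit} explains what is borrowed. Theorem~C is proved by adjoining roots of $g$ and working modulo prime powers.

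\section{Discussion of the conjectures}

\subsection{Known results}

Following Chadha and Passi \cite{CP}, let $E(\IQ)$ be the class of groups $G$ such that $G$ and all reduced centralizers $N_g$ have finite rational homological dimension. These groups satisfy the Burghelea conjecture.

\begin{rem}
The closest earlier results on the Burghelea conjecture are the following.
\begin{enumerate}
\item Eckmann \cite{eckmann} treated groups with $\hd_\IQ<\infty$ which are nilpotent, torsion-free solvable, or linear in characteristic zero, and groups with $\cd_\IQ\le2$.
\item Ji \cite{ji} treated hyperbolic groups, arithmetic groups and groups of polynomial growth. Closure properties of $E(\IQ)$ are in \cite{CP,ji}.
\item The list in \cite[Theorem A]{EM} consists of $\mathrm{CAT}(0)$ groups with $\hd_\IQ<\infty$, systolic groups, mapping class groups, discrete subgroups of almost connected Lie groups and $3$-manifold groups. That theorem also covers relatively hyperbolic groups whose peripheral subgroups satisfy the conjecture.
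\item Dranishnikov \cite{dranB} proved the conjecture when $\cd(G)<\infty$ and each $N_g$ has vanishing rational homology in infinitely many degrees.
\end{enumerate}
The Bass conjecture, which is implied by the Burghelea conjecture, has now been established for all groups \cite{openai}.
\end{rem}

\begin{rem}\label{rem:knowndim}
Dranishnikov \cite{dranA} proved $\cd(G)\le\asdim(G)$ when $BG$ is finitely dominated. Gersten \cite{gersten} proved that cohomological dimension is a quasi-isometry invariant within the class of groups of type $\FP$. Sauer \cite{sauer} proved that $\cd_\IQ(G)\le\cd_\IQ(G')$ for a coarse embedding $G\to G'$, provided that $G$ is amenable or $\cd_\IQ(G)<\infty$. Margolis \cite{margolis} introduced a coarse cohomological dimension, which agrees with the usual one whenever the latter is finite.
\end{rem}

\subsection{Homological dimension}

All groups are countable and carry proper left-invariant metrics. Unadorned tensor products are over $\IQ$ and have the diagonal action. Recall that the tensor product of a free $\IQ G$-module with any $\IQ G$-module is free. Type $\FP_n(\IQ)$ refers to resolutions over $\IQ G$, and type $\FP_n$ to resolutions over $\IZ G$. We write $\IQ^G$ for the algebra of all functions $G\to\IQ$, with the action $(gb)(x)=b(g^{-1}x)$. The constants form a trivial submodule.

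\begin{lem}\label{lem:gysin}
Let $z$ be a central element of infinite order in a group $C$. Let $N=C/\langle z\rangle$, and let $e\in H^2(N;\IZ)$ be the Euler class.
\begin{enumerate}
\item If $\hd_\IQ(C)\le d$ and $e$ is nilpotent in $H^\ast(N;\IQ)$, then $\hd_\IQ(N)\le d-1$.
\item If $\cd_\IQ(C)\le d$, then the $\IQ N$-module $\IQ^N$ has projective dimension at most $d-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For every $\IQ N$-module $L$ we have the exact Gysin sequences
\begin{gather*}
H_{j+2}(N;L)\xrightarrow{e\cap}H_j(N;L)\to H_{j+1}(C;L),\\
H^{j+1}(C;L)\to H^j(N;L)\xrightarrow{e\cup}H^{j+2}(N;L).
\end{gather*}
In the first case, cap product with $e$ maps onto $H_j(N;L)$ for all $j\ge d$. Since $e$ is nilpotent, these groups vanish.

In the second case, let $V$ be a $\IQ N$-module and put $L=\Hom_\IQ(\IQ^N,V)$, so that $\Ext^j_{\IQ N}(\IQ^N,V)=H^j(N;L)$. Now $L$ is equivariantly a module over the algebra $\IQ^N$. Hence $e$ acts on $H^\ast(N;L)$ through its image in $H^2(N;\IQ^N)$, which is zero by Shapiro's lemma. The second sequence gives $H^j(N;L)=0$ for $j\ge d$.
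\end{proof}

The next lemma is essentially due to Kropholler \cite{kropholler}.

\begin{lem}\label{lem:exponent}
Let $G$ be of type $\FP_\infty$ with $\cd_\IQ(G)\le d$. Then there is an integer $m\ge1$ such that $\cd_{\IZ[1/m]}(G)\le d$ and the order of every finite subgroup of $G$ divides $m$.
\end{lem}

\begin{proof}
Let $P_\ast$ be a resolution of $\IZ$ by finitely generated free $\IZ G$-modules, and let $\Omega=\coker(P_{d+1}\to P_d)$. This module is finitely generated and $\IZ$-torsion-free. The surjection $P_d\to\Omega$ splits rationally. Clearing denominators, we find $m$ such that $m\cdot\id_\Omega$ factors through $P_d$. So $\Omega$ becomes projective when $m$ is inverted. If $F$ is a finite subgroup, then $m$ annihilates $H^j(F;V)=\Ext^{j-d}_{\IZ F}(\Omega,V)$ for all $j>d$ and all $V$. By dimension shifting it annihilates the Tate cohomology group $\widehat H^0(F;\IZ)=\IZ/|F|$.
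\end{proof}

We also use three published facts.

\begin{lem}\label{lem:facts}
Let $R$ be a commutative ring.
\begin{enumerate}
\item If $z\in C$ is central of infinite order and $C$ is of type $\FP_n$ over $R$, then so is $C/\langle z\rangle$ \cite[Proposition 2.7]{bieri}.
\item (Serre) If $H<G$ has finite index and the orders of the finite subgroups of $G$ are invertible in $R$, then $\cd_R(G)=\cd_R(H)$ \cite[Theorem 5.11]{bieri}.
\item If $H<G$ has finite index $k$ and there is a $d$-dimensional model for $\Eu H$, then there is a model for $\Eu G$ of dimension at most $kd$ \cite[Theorem 2.4]{lueck}.
\end{enumerate}
\end{lem}

\section{A criterion for projectivity}

Let $E_\ast$ be the homogeneous bar resolution of $\IQ$ over $\IQ G$. So $E_j$ has the tuples $(g_0,\dots,g_j)$ as a $\IQ$-basis, and $\partial=\sum_i(-1)^i\partial_i$, where $\partial_i$ deletes $g_i$. We denote the augmentation by $\varepsilon\colon E_0\to\IQ$.

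\begin{defn}
Let $S$ be a finite symmetric generating set of $G$ with $1\in S$. An \emph{$S$-path of length $n$} is a tuple $(g_0,\dots,g_n)$ with $g_{i-1}^{-1}g_i\in S$ for all $i$.
\end{defn}

\begin{thm}\label{thm:paths}
For every $q$ there is an integer $n\ge1$ with the following property. If $G$ and $S$ are as above and $|S|\le q$, then there is a $\IQ G$-linear chain map $\Phi\colon E_\ast\to E_\ast$ with $\varepsilon\Phi=\varepsilon$ which vanishes on every $S$-path of length $n$.
\end{thm}

\begin{rem}\label{rem:credit}
The sparse-chain theorem of \cite{openai} says that invariant complex-valued cocycles vanish on high-dimensional cycles whose simplices span connected subgraphs. From there we take the basic comparison: such a simplex has volume $1/n!$ in coordinates in which distance functions have gradient at most $\sqrt n$, and there are only exponentially many such simplices.

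The proof in \cite{openai} develops Papasoglu's minimal separating sets \cite{papasoglu} and shows that the value of a cocycle is arbitrarily small. For arbitrary modules we need exact vanishing on the chain level. We obtain it from Voronoi decompositions with exponentially distributed shifts, as introduced by Miller, Peng and Xu \cite{MPX}, combined with the Lov\'asz local lemma.
\end{rem}

\subsection{Two probabilistic lemmas}

The first lemma is an invariant form of the local lemma. It comes from the algorithm of Moser and Tardos \cite{MT}; for results of this kind see Kun \cite{kun} and Bernshteyn \cite{bernshteyn}. We include the proof in the form we need. In this subsection and the next, $\mathrm e$ is Euler's number.

\begin{lem}\label{lem:lll}
Let $K$ be a compact interval with a Borel probability measure $\theta$, and let $I$ be a countable $G$-set. For $i\in I$ let $V_i\subset G$ be finite and non-empty, and let $B_i\subset K^G$ be a Borel set depending only on the coordinates in $V_i$. Assume $V_{gi}=gV_i$ and $B_{gi}=gB_i$.

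Call $i$ and $j$ \emph{neighbours} if $V_i\cap V_j\ne\emptyset$. Suppose that each $i$ has at most $D$ neighbours, itself included, that $\theta^G(B_i)\le\beta$ for all $i$, and that $\mathrm e\beta D<1$. Then there is a $G$-invariant Borel probability measure $\nu$ on $K^G$ with $\nu(B_i)=0$ for all $i$.
\end{lem}

\begin{proof}
For every $a\in G$ take an infinite list of independent samples from $\theta$, and let $\xi_a$ start at the first of them. We proceed in rounds. In each round every $i\in I$ receives a fresh independent priority, uniform in $[0,1]$. An index $i$ is \emph{active} if currently $\xi\in B_i$. We \emph{resample} every active $i$ whose priority is smaller than those of its other active neighbours: for each $a\in V_i$ we replace $\xi_a$ by the next sample in its list. Distinct indices resampled in the same round are not neighbours.

To a resampling of $i$ in round $t$ we associate a finite labelled tree. The root has label $i$. We go through the rounds $s=t-1,\dots,1$. If $j$ was resampled in round $s$, and some vertex coming from a round later than $s$ is labelled by a neighbour of $j$, we attach a child with label $j$ to a deepest such vertex.

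Two vertices whose labels are neighbours come from different rounds, and the one from the earlier round is strictly deeper. In particular, the children of a vertex have distinct labels. Let $v$ be a vertex with label $j$ and let $a\in V_j$. The number of times $\xi_a$ was replaced before the round of $v$ is the number of vertices deeper than $v$ whose label $j'$ satisfies $a\in V_{j'}$. So the labelled tree determines which samples made $j$ active at $v$, and these sets of samples are disjoint for different vertices. Hence a given labelled tree with $k$ vertices occurs with probability at most $\beta^k$.

The possible trees with root label $i$ and $k$ vertices inject into the set of $k$-vertex rooted subtrees of the $D$-ary tree. So there are at most $\frac1k\binom{Dk}{k-1}\le(\mathrm eD)^k$ of them. Different resamplings of $i$ give different trees, because the numbers of vertices labelled $i$ differ. The expected number of resamplings of $i$ is therefore at most $\sum_k(\mathrm e\beta D)^k<\infty$.

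It follows that almost surely every $\xi_a$ is eventually constant. An active index is resampled in a given round with conditional probability at least $1/D$, so almost surely no index is active for the limit configuration. Let $\nu$ be the law of this configuration. It is invariant because the procedure is equivariant.
\end{proof}

Let $T=\{t\in\IR^n:1\ge t_1\ge\dots\ge t_n\ge0\}$. This simplex has volume $1/n!$.

\begin{lem}\label{lem:ties}
Let $(f_a)_{a\in A}$ be a finite family of affine functions on $\IR^n$ whose partial derivatives lie in $[-1,1]$. Let $(\zeta_a)_{a\in A}$ be independent exponential random variables of rate $\kappa$. The probability that, for some $t\in T$, the maximum of $\zeta_a-f_a(t)$ is attained by at least $n+1$ indices $a$ is at most $(2\kappa\sqrt n)^n/n!$.
\end{lem}

\begin{proof}
We may assume $|A|\ge n+1$. For $J\subset A$ with $|J|=n+1$, let $W_J$ be the event that there is $(t,y)\in T\times\IR$ with $\zeta_a=f_a(t)+y$ for $a\in J$ and $\zeta_b\le f_b(t)+y$ for $b\notin J$. We must bound the probability of $\bigcup_JW_J$.

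Consider the affine map $(t,y)\mapsto(f_a(t)+y)_{a\in J}$. Subtracting one row from the others and applying Hadamard's inequality, we see that its determinant has absolute value at most $(2\sqrt n)^n$. If the determinant vanishes, then $W_J$ is a null set. Otherwise we use this map as a change of variables. Write $\rho_a=\rho_a(t,y)$ for the density of $\zeta_a$ at $f_a(t)+y$, and put $u_a=\IP(\zeta_a>f_a(t)+y)$. In both cases we get
\[
\IP(W_J)\le(2\sqrt n)^n\int_T\int_\IR\ \prod_{a\in J}\rho_a\prod_{b\notin J}(1-u_b)\,dy\,dt .
\]
For the exponential distribution, $\rho_a\le\kappa u_a$. We apply this to all but one of the indices in $J$. The sum of the integrands over all $J$ is then at most
\[
\kappa^n\sum_{a\in A}\rho_a\sum_{\substack{J'\subset A\setminus\{a\}\\|J'|=n}}\ \prod_{b\in J'}u_b\prod_{b\notin J'\cup\{a\}}(1-u_b).
\]
For fixed $t$, the double sum is the density at $y$ of the $(n+1)$-st largest of the variables $\zeta_a-f_a(t)$. Its integral over $y$ is $1$, and integrating over $T$ gives the claim.
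\end{proof}

\subsection{A chain map which vanishes on paths}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Let $\dist$ be the word metric of $S$. Balls of integer radius $r$ have at most $q^r$ elements. Choose $n$, depending only on $q$, so large that
\begin{equation}\label{eq:n}
\beta:=q^{3n+1}\exp(-n^{5/4})+\frac{2\,(2n^{3/4})^n}{n!}\quad\text{and}\quad D:=q^{7n+2}\quad\text{satisfy}\quad\mathrm e\beta D<1.
\end{equation}
This is possible since $n!\ge(n/\mathrm e)^n$.

\paragraph{Scores.}
For $\xi\in[0,n]^G$, $a\in G$ and a finitely supported probability measure $\mu$ on $G$, put
\[
s_a(\mu)=\xi_a-\sum_x\mu(x)\dist(a,x),\qquad s(\mu)=\max_{a\in G}s_a(\mu).
\]
Suppose that $\mu$ is supported within distance $r$ of $x_0$. Then $s_{x_0}(\mu)\ge-r$ and $s_a(\mu)\le n+r-\dist(a,x_0)$. So the maximum exists, and
\begin{equation}\label{eq:local}
s_a(\mu)<s(\mu)-1\quad\text{whenever}\quad\dist(a,x_0)>n+2r+1 .
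\end{equation}

\paragraph{Choice of the shifts.}
Let $0<\eta\le1$, and let $\sigma=(g_0,\dots,g_n)$ be an $S$-path. Let $B_\sigma$ be the closed set of those $\xi$ for which there is a convex combination $\mu=\sum_i\lambda_i\delta_{g_i}$ such that at least $n+1$ elements $a$ satisfy $s_a(\mu)\ge s(\mu)-\eta$. By \eqref{eq:local}, $B_\sigma$ depends only on the coordinates in the ball $V_\sigma$ of radius $3n+1$ about $g_0$. At most $q^{6n+2}q^n=D$ paths $\tau$ of length $n$ satisfy $V_\tau\cap V_\sigma\neq\emptyset$.

Let $\xi_a=\min(\zeta_a,n)$, where the $\zeta_a$ are independent exponential variables of rate $n^{1/4}$. The probability that $\xi$ and $\zeta$ differ somewhere on $V_\sigma$ is at most the first summand of $\beta$. In the coordinates $t_i=\lambda_i+\dots+\lambda_n$ on $T$ we have
\[
\sum_i\lambda_i\dist(a,g_i)=\dist(a,g_0)+\sum_{i=1}^nt_i\big(\dist(a,g_i)-\dist(a,g_{i-1})\big).
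\]
Since $\sigma$ is a path, Lemma~\ref{lem:ties} applies to these functions, with $A=V_\sigma$.

As $\eta\to0$, the event that somewhere on $T$ at least $n+1$ indices come within $\eta$ of the maximum decreases to the event of that lemma, because $T$ is compact. There are only finitely many $G$-orbits of paths of length $n$. So we can fix $\eta$ with $\IP(B_\sigma)\le\beta$ for all $\sigma$. By \eqref{eq:n} and Lemma~\ref{lem:lll}, there is an invariant probability measure $\nu$ on $[0,n]^G$ for which all $B_\sigma$ are null sets.

\paragraph{The chain map for fixed shifts.}
For fixed $\xi$ define a partition of unity by
\[
\psi_a=\max(0,\,s_a-s+\eta),\qquad\varphi_a=\psi_a\Big/\sum_b\psi_b .
\]
For an arbitrary tuple $\sigma=(g_0,\dots,g_j)$ we regard $\varphi_a$ as a function on the standard simplex $\Delta^j$, via $\lambda\mapsto\sum_i\lambda_i\delta_{g_i}$. This is compatible with passing to faces. By \eqref{eq:local}, all $\varphi_a$ with $a$ outside a finite set vanish on $\Delta^j$, and this set is independent of $\xi$. The functions $\varphi_a$ are continuous, and smooth on the cells of a finite polyhedral subdivision. Their derivatives are bounded independently of $\xi$, since the denominator is at least $\eta$. Put
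\[
\Phi_\xi(\sigma)=\sum_{a_0,\dots,a_j}\Big(\int_{\Delta^j}\varphi_{a_0}\,d\varphi_{a_1}\wedge\dots\wedge d\varphi_{a_j}\Big)\,(a_0,\dots,a_j)\ \in\ E_j\otimes\IR .
\]
We have $\sum_a\varphi_a=1$ and $\sum_ad\varphi_a=0$. Therefore $\varepsilon\Phi_\xi=\varepsilon$, and the coefficient of $(b_1,\dots,b_j)$ in $\partial\Phi_\xi(\sigma)$ is
\[
\int_{\Delta^j}d\varphi_{b_1}\wedge\dots\wedge d\varphi_{b_j}=\int_{\partial\Delta^j}\varphi_{b_1}\,d\varphi_{b_2}\wedge\dots\wedge d\varphi_{b_j}.
\]
The right hand side is its coefficient in $\Phi_\xi(\partial\sigma)$. So $\Phi_\xi$ is a chain map. Moreover, $\Phi_{g\xi}(g\sigma)=g\Phi_\xi(\sigma)$.

Let $\sigma$ be an $S$-path of length $n$, and let $\xi\notin B_\sigma$. At each point of $\Delta^n$ at most $n$ of the $\varphi_a$ are non-zero. Consider an interior point at which all $\varphi_a$ are differentiable. Those which vanish there have a minimum, so their differentials vanish. The remaining differentials sum to zero, so they span a space of dimension at most $n-1$. Thus all the integrands vanish almost everywhere, and $\Phi_\xi(\sigma)=0$.

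\paragraph{Averaging.}
The coefficients of $\Phi_\xi(\sigma)$ are bounded Borel functions of $\xi$, supported on a fixed finite set of tuples. Hence $\int\Phi_\xi\,d\nu(\xi)$ is a chain map $E_\ast\to E_\ast\otimes\IR$. It is equivariant, preserves the augmentation, and vanishes on the $S$-paths of length $n$. We obtain $\Phi$ by applying to the coefficients a $\IQ$-linear map $\IR\to\IQ$ which fixes $1$.
\end{proof}

\subsection{Projective modules}

Testing a module by tensoring it with a module of functions goes back to Benson \cite{benson} and to Cornick and Kropholler \cite{CK}, who used it for hierarchically decomposable groups. Over $\IQ$, and for finitely generated modules, we can now do this for all finitely generated groups.

\begin{thm}\label{thm:module}
Let $G$ be a finitely generated group, and let $B$ be a $\IQ G$-module with a non-zero fixed vector $\mathbf 1$. Let $M$ be a finitely generated $\IQ G$-module such that the map $M\to M\otimes B$, $m\mapsto m\otimes\mathbf 1$, factors through a projective module. Then $M$ is projective.
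\end{thm}

\begin{proof}
Since $M$ is finitely generated, the map factors as $M\to F\xrightarrow{\phi}M\otimes B$, where $F$ is free on finitely many generators $f_l$. Choose a finite-dimensional subspace $M_0\subset M$ which generates $M$ and satisfies $\phi(f_l)\in M_0\otimes B$ for all $l$. Composing $M\to F$ with the $\IQ G$-linear map $f_l\mapsto(1)\otimes\phi(f_l)$, we obtain
\[
h\colon M\to E_0\otimes M\otimes B\quad\text{with}\quad(\varepsilon\otimes\id)h(m)=m\otimes\mathbf 1 .
\]
As $M_0$ is finite-dimensional, there is a finite symmetric generating set $S\ni1$ such that
\begin{equation}\label{eq:support}
h(xM_0)\subset\sum_{g\in xS}(g)\otimes gM_0\otimes B\qquad\text{for all }x\in G.
\end{equation}

\paragraph{Iteration.}
Put $E_{-1}=\IQ$, and let $\partial=\partial_0=\varepsilon$ on $E_0$. We define $\IQ G$-linear maps
\[
h_j\colon M\to E_j\otimes M\otimes B^{\otimes(j+1)},\qquad j\ge-1,
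\]
as follows. Let $h_{-1}=\id_M$. To obtain $h_j$ from $h_{j-1}$, apply $h$ to the factor $M$. Append the new group element to the tuple, and place the new factor $B$ last.

By \eqref{eq:support} and induction, only $S$-paths occur in the image of $h_j$. Deleting $g_i$ amounts to replacing the corresponding application of $h$ by $m\mapsto m\otimes\mathbf 1$. So $\partial_ih_j$ is obtained from $h_{j-1}$ by inserting $\mathbf 1$ in position $i$, where the factors $B$ are numbered $0,\dots,j$.

Let $\bar B=B/\IQ\mathbf 1$. Put $J^{-1}=\IQ$ and $J^j=\bar B^{\otimes j}\otimes B$ for $j\ge0$. The maps $\delta(1)=\mathbf 1$ and $\delta(x\otimes b)=x\otimes\bar b\otimes\mathbf 1$ form an exact sequence
\[
0\to J^{-1}\xrightarrow{\delta}J^0\xrightarrow{\delta}J^1\xrightarrow{\delta}\cdots .
\]
Let $t_j\colon M\to E_j\otimes M\otimes J^j$ be $h_j$ followed by the projection of the first $j$ factors $B$ to $\bar B$. Then $\partial_it_j=0$ for $i<j$, and $\partial_jt_j=\delta t_{j-1}$. Hence
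\begin{equation}\label{eq:zigzag}
t_{-1}=\id_M,\qquad\partial t_j=(-1)^j\delta t_{j-1}\quad(j\ge0).
\end{equation}
Take $n$ and $\Phi$ from Theorem~\ref{thm:paths}, and replace each $t_j$, $j\ge0$, by $(\Phi\otimes\id)t_j$. The relations \eqref{eq:zigzag} are preserved, and now $t_n=0$.

\paragraph{Descent.}
For $j\ge0$ the complex $E_j\otimes M\otimes J^\ast$ is split exact over $\IQ G$. Indeed, the map $(g_0,\dots,g_j)\otimes v\mapsto(g_0,\dots,g_j)\otimes g_0^{-1}v$ identifies it with the tensor product of $E_j$ and an exact complex of vector spaces with trivial action.

Suppose that we have $\IQ G$-linear maps $t_{-1},\dots,t_k$ satisfying \eqref{eq:zigzag}, with $k\ge1$ and $t_k=0$. Then $\delta t_{k-1}=0$. So $t_{k-1}=\delta u$ for some $\IQ G$-linear map
\[
u\colon M\to E_{k-1}\otimes M\otimes J^{k-2}.
\]
If $k\ge2$, replace $t_{k-1}$ by $0$ and $t_{k-2}$ by $t_{k-2}-(-1)^{k-1}\partial u$. Since $\partial\delta=\delta\partial$ and $\partial^2=0$, the relations \eqref{eq:zigzag} still hold for $j\le k-1$. We may thus lower $k$ from $n$ to $1$.

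For $k=1$ we have $u\colon M\to E_0\otimes M$ and $\delta\partial u=\partial t_0=\delta\circ\id_M$. As $\delta$ is injective on $M\otimes J^{-1}$, we get $\partial u=\id_M$. So $M$ is a direct summand of the free module $E_0\otimes M$.
\end{proof}

\begin{cor}\label{cor:criterion}
Let $G$ be finitely generated, and let $B$ be a $\IQ G$-module with a non-zero fixed vector. Then $\cd_\IQ(G)\le d$ in each of the following cases.
\begin{enumerate}
\item $B$ has projective dimension at most $d$, and $G$ is of type $\FP_d(\IQ)$.
\item $B$ has flat dimension at most $d$, and $G$ is of type $\FP_{d+1}(\IQ)$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $P_\ast$ be a free resolution of $\IQ$ which is finitely generated in degrees $\le d$, respectively $\le d+1$. Put $M=\coker(P_{d+1}\to P_d)$. Since $P_\ast\otimes B$ is a free resolution of $B$, the module $M\otimes B$ is projective in the first case and flat in the second. In the second case $M$ is finitely presented, so every map from $M$ to a flat module factors through a free module. In both cases Theorem~\ref{thm:module} shows that $M$ is projective.
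\end{proof}

\section{Groups of finite asymptotic dimension}

To prove Theorem~A we bound the flat dimension of $\IQ^G$. The arguments of this section are close to those of \cite{sauer,margolis}. Let $E^R_\ast\subset E_\ast$ be the subcomplex spanned by the tuples of diameter at most $R$. Each $E^R_j$ is a finitely generated free $\IQ G$-module.

\begin{defn}
A group $G$ is \emph{coarsely $d$-compressible} if for every $R$ there are a constant $r$ and a $\IQ$-linear chain map $f\colon E^R_\ast\to E_\ast$ such that:
\begin{itemize}
\item $\varepsilon f=\varepsilon$, and $f$ vanishes in degrees greater than $d$;
\item the entries of all tuples occurring in $f(g_0,\dots,g_j)$ lie within distance $r$ of $g_0$.
\end{itemize}
We do not require $f$ to be equivariant.
\end{defn}

\begin{lem}\label{lem:compress}
A group $G$ is coarsely $d$-compressible if $\asdim(G)\le d$, or if $G$ embeds coarsely into a group $G'$ with $\hd_\IQ(G')\le d$.
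\end{lem}

\begin{proof}
Suppose that $\asdim(G)\le d$. Given $R$, there is a partition of $G$ into uniformly bounded sets such that every ball of radius $R$ meets at most $d+1$ of them \cite{BD}. Choose a point in each set, and let $u\colon G\to G$ send an element to the point chosen in its set. Let $f$ be the chain map induced by $u$, followed by the antisymmetrization chain map
\[
(g_0,\dots,g_j)\mapsto\frac1{(j+1)!}\sum_\pi\operatorname{sgn}(\pi)\,(g_{\pi(0)},\dots,g_{\pi(j)}).
\]
For $j>d$, the image under $u$ of a tuple in $E^R_j$ has a repeated entry, so $f$ kills it.

Next we treat $G'$ itself, writing $E_\ast$ for its bar resolution. The module $\coker(E_{d+1}\to E_d)$ is flat, and $\coker(E^R_{d+1}\to E^R_d)$ is finitely presented. So the natural map from the latter to the former factors through a free module, and hence lifts to $E_d$. Let $f$ be given by this lift in degree $d$, by the inclusion in lower degrees, and by zero in higher degrees. This is a chain map. It is equivariant, so the constant $r$ exists.

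Finally, let $\iota\colon G\to G'$ be a coarse embedding. Choose $\pi\colon G'\to G$ such that $\iota\pi(x)$ is a point of $\iota(G)$ nearest to $x$. If $x$ is within distance $r$ of $\iota(g)$, then $\iota\pi(x)$ is within distance $2r$ of $\iota(g)$. So the distance from $\pi(x)$ to $g$ is bounded in terms of $r$. Hence $\pi_\ast f\iota_\ast$ has the required properties, if $f$ is chosen for $G'$ at a sufficiently large scale.
\end{proof}

\begin{lem}\label{lem:flat}
If $G$ is coarsely $d$-compressible, then $\IQ^G$ has flat dimension at most $d$ over $\IQ G$.
\end{lem}

\begin{proof}
We identify $E_j\otimes\IQ^G$ with the space of functions $c\colon G\to E_j$ whose values lie in the span of finitely many tuples. The action is $(gc)(x)=g\,c(g^{-1}x)$. Given $R$ and $f$ as in the definition, put
\[
\tilde f(c)(x)=x\,f\big(x^{-1}c(x)\big)\qquad\text{for }c\in E^R_j\otimes\IQ^G .
\]
The values of $\tilde f(c)$ involve only finitely many tuples, since the metric is proper and left-invariant and $f$ moves entries a bounded distance. Substituting shows that $\tilde f(gc)=g\tilde f(c)$.

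So $\tilde f\colon E^R_\ast\otimes\IQ^G\to E_\ast\otimes\IQ^G$ is a $\IQ G$-linear chain map over the identity of $\IQ^G$. Its source consists of free modules, and its target is a free resolution of $\IQ^G$. Hence $\tilde f$ is chain homotopic to the inclusion over $\IQ G$.

Let $V$ be a right $\IQ G$-module. Every class in $\Tor^{\IQ G}_j(V,\IQ^G)$ is represented by a cycle in $V\otimes_{\IQ G}(E^R_j\otimes\IQ^G)$ for some $R$. For $j>d$ this class is zero, because $\tilde f$ vanishes in degree $j$.
\end{proof}

\begin{proof}[Proof of Theorem A]
A group of type $\FP_{d+1}(\IQ)$ is finitely generated. Apply Lemmas \ref{lem:compress} and~\ref{lem:flat}, and then the second case of Corollary~\ref{cor:criterion} with $B=\IQ^G$.
\end{proof}

\begin{cor}\label{cor:qi}
Let $G$ and $G'$ be quasi-isometric finitely generated groups, and let $G$ be of type $\FP_\infty(\IQ)$. Then $\cd_\IQ(G)=\cd_\IQ(G')$, where the value $\infty$ is allowed. In particular, type $\FP(\IQ)$ is a quasi-isometry invariant.
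\end{cor}

\begin{proof}
Type $\FP_\infty(\IQ)$ is a quasi-isometry invariant; see \cite{alonso}, and \cite{margolis} for general coefficient rings. So Theorem~A applies in both directions.
\end{proof}

\begin{rem}
The bound in Theorem~A is attained by $\IZ^d$. The hypothesis $\FP_{d+1}(\IQ)$ cannot in general be weakened to $\FP_d(\IQ)$: the lamplighter group $\IZ/2\wr\IZ$ is finitely generated and has asymptotic dimension $1$, but its rational cohomological dimension is $2$. The analogous statements in characteristic $p$ fail for $G=\IZ/p$. Our averaging argument does not give the integral inequality for torsion-free groups which is also proposed in \cite{EM}.
\end{rem}

\section{Reduced centralizers}

\subsection{Centralizers of finite type}

\begin{prop}\label{prop:central}
Let $C$ be a finitely generated group of type $\FP_{d-1}(\IQ)$ with $\cd_\IQ(C)\le d$. If $z\in C$ is central of infinite order, then $\cd_\IQ(C/\langle z\rangle)\le d-1$.
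\end{prop}

\begin{proof}
By Lemma~\ref{lem:facts}, the finitely generated group $N=C/\langle z\rangle$ is of type $\FP_{d-1}(\IQ)$. By Lemma~\ref{lem:gysin}, the module $\IQ^N$ has projective dimension at most $d-1$. Apply the first case of Corollary~\ref{cor:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Asymptotic dimension and homological dimension do not increase on passing to subgroups. So Theorem~A gives $\cd_\IQ(C_g)<\infty$, and Proposition~\ref{prop:central} applies to $C_g$.
\end{proof}

\begin{cor}
Semihyperbolic groups of finite asymptotic dimension or finite rational homological dimension lie in $E(\IQ)$.
\end{cor}

\begin{proof}
Semihyperbolic groups are of type $\FP_\infty$, and centralizers of elements in them are again semihyperbolic \cite{AB}. Apply Theorems A and B.
\end{proof}

This includes $\mathrm{CAT}(0)$ groups and biautomatic groups which satisfy either dimension hypothesis.

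\begin{cor}\label{cor:centre}
Let $G$ be of type $\FP_\infty$, and suppose that $\asdim(G)$ or $\hd_\IQ(G)$ is finite. Then the centre of $G$ is finitely generated. This applies in particular to every group with a finite classifying space.
\end{cor}

\begin{proof}
By Theorem~A we have $\cd_\IQ(G)<\infty$. Since $\cd_\IQ(\IZ^r)=r$, the centre $Z$ contains a free abelian subgroup $A$ of finite rank such that $Z/A$ is a torsion group. We divide out a basis of $A$ one element at a time. By Lemma~\ref{lem:facts} and Proposition~\ref{prop:central}, the group $G/A$ is of type $\FP_\infty$ and has finite rational cohomological dimension. By Lemma~\ref{lem:exponent}, the orders of its finite subgroups are bounded. So its locally finite subgroup $Z/A$ is finite.
\end{proof}

\subsection{Elements with few roots}

The next proposition parallels Linnell's theorem \cite{linnell} that a failure of the Bass conjecture forces the existence of divisible elements. We write $\IZ_{(p)}$ for the localization of $\IZ$ at the prime $p$.

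\begin{prop}\label{prop:roots}
Let $z$ be a central element of infinite order in a group $C$, let $N=C/\langle z\rangle$, and let $p$ be a prime. Assume one of the following.
\begin{enumerate}
\item There is a $d$-dimensional model for $\Eu C$, and for some $k\ge0$ the group $N$ has no element of order $p^{k+1}$.
\item We have $\cd_{\IZ_{(p)}}(C)\le d$, and $z$ has no $p$-th root in $C$.
\end{enumerate}
Then $\hd_\IQ(N)\le d-1$.
\end{prop}

\begin{proof}
In the second case $N$ has no element of order $p$. Indeed, suppose that $w^p=z^l$ with $w\notin\langle z\rangle$. If $p$ divides $l$, then $wz^{-l/p}$ has order $p$, contradicting $\cd_{\IZ_{(p)}}(C)<\infty$. Otherwise $al+bp=1$ for some integers $a,b$, and $(w^az^b)^p=z$. So we put $k=0$ in the second case.

In both cases $\hd_\IQ(C)\le d$. By Lemma~\ref{lem:gysin} it suffices to show that the Euler class $e\in H^2(N;\IZ)$ is rationally nilpotent. Fix $n$ with $2n>p^kd$.

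\paragraph{Adjoining a root.}
For $r>k$ let
\[
\Gamma=(C\times\IZ)/\langle(z,-p^r)\rangle .
\]
The second coordinate defines a surjection $\chi\colon\Gamma\to\IZ/p^r$ with kernel $C$. The first coordinate defines a surjection $\pi\colon\Gamma\to N$. Its kernel is generated by the class $t$ of $(1,1)$, which is central and satisfies $t^{p^r}=z$. The Euler class of this extension is $p^re$. So the Gysin sequence shows that
\begin{equation}\label{eq:inj}
\pi^\ast\colon H^\ast(N;\IZ/p^r)\to H^\ast(\Gamma;\IZ/p^r)\quad\text{is injective.}
\end{equation}
The central extension $C\times\IZ\to\Gamma$ maps both to $C\to N$ and to $\IZ\to\IZ/p^r$. Hence $\pi^\ast e=-\chi^\ast u$, where $u\in H^2(\IZ/p^r;\IZ)$ is the class of the last extension. Let $P=\IZ/p^{r-k}$, and let $\chi'\colon\Gamma\to P$ be the reduction of $\chi$. The class of $\IZ\to P$ pulls back to $p^ku$. Therefore $\pi^\ast(p^ke)$ is pulled back from $P$ along $\chi'$.

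The group $K=\ker\chi'$ contains $C$ with index $p^k$, and it contains all torsion elements of $\Gamma$. To see the latter, let $(w,j)$ represent a torsion element. Let $m$ be the order of $w$ in $N$, say $w^m=z^l$. Then the $m$-th power of our element is $t^{lp^r+jm}$, which forces $jm=-lp^r$. Since $p^{k+1}$ does not divide $m$, it follows that $p^{r-k}$ divides $j$.

\paragraph{Vanishing modulo $p^r$.}
We claim that
\begin{equation}\label{eq:vanish}
\pi^\ast(p^ke)^n=0\quad\text{in }H^{2n}(\Gamma;\IZ/p^r).
\end{equation}
In the second case $K=C$, so $\Gamma$ has no $p$-torsion. Serre's theorem in Lemma~\ref{lem:facts} gives $\cd_{\IZ_{(p)}}(\Gamma)\le d$, and the claim follows.

In the first case Lemma~\ref{lem:facts} provides a finite-dimensional model $X$ for $\Eu\Gamma$, and a model for $\Eu K$ of dimension at most $p^kd$. As $X$ is also a model for $\Eu K$, the cohomology of $Y=X/K$ vanishes above degree $p^kd$. All stabilizers of the action of $\Gamma$ on $X$ lie in $K$. So $P$ acts freely on $Y$, and the map $B\Gamma\to BP$ factors up to homotopy through $Y/P$.

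Since $Y/P$ is finite-dimensional, there is a largest $j$ with $H^j(Y/P;\IF_p)\neq0$. The augmentation ideal $I$ of $\IF_p[P]$ has a finite filtration whose quotients are trivial modules $\IF_p$. So $H^{j+1}(Y/P;I)=0$, and the map
\[
H^j(Y;\IF_p)\cong H^j(Y/P;\IF_p[P])\to H^j(Y/P;\IF_p)
\]
is onto. Hence $j\le p^kd$. Filtering the coefficients, we get $H^{2n}(Y/P;\IZ/p^r)=0$. This proves \eqref{eq:vanish}.

\paragraph{Conclusion.}
Let $c\in H_{2n}(N;\IZ)$. By \eqref{eq:inj} and \eqref{eq:vanish}, the integer $p^{kn}\langle e^n,c\rangle$ is divisible by $p^r$. Since $n$ does not depend on $r$, this integer is zero. Thus $e^n=0$ in $H^{2n}(N;\IQ)=\Hom(H_{2n}(N;\IZ),\IQ)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
In the first case a model for $\Eu G$ is also a model for $\Eu C_g$, and Proposition~\ref{prop:roots} applies directly.

In the second case Theorem~A and Lemma~\ref{lem:exponent} give an integer $m$ with $\cd_{\IZ[1/m]}(G)<\infty$. Choose a prime $p$ not dividing $m$ such that $g$ has no $p$-th root. Then $\cd_{\IZ_{(p)}}(C_g)<\infty$, and the second case of Proposition~\ref{prop:roots} applies.
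\end{proof}

\begin{cor}\label{cor:rf}
Suppose that $G$ has a finite-dimensional model for $\Eu G$, that the orders of its torsion elements are bounded, and that its finitely generated subgroups are residually finite. Then $G\in E(\IQ)$.

In particular, every residually finite group of finite virtual cohomological dimension satisfies the Burghelea conjecture.
\end{cor}

\begin{proof}
Let $d$ be the dimension of the model, and let $a$ be a common multiple of the orders of the torsion elements. Let $g$ have infinite order, and let $H<C_g$ be a finitely generated subgroup containing $g$. Choose a finite quotient $\bar H$ of $H$ in which $g^a$ is non-trivial, and a prime $p$ dividing the order of its image.

Suppose that $w\in H$ has order $p^k$ modulo $\langle g\rangle$. Write $w^{p^k}=g^{p^il}$, where $i\le k$ is as large as possible. The element $w^{p^{k-i}}g^{-l}$ has order exactly $p^i$, so $p^i$ divides $a$ and
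\[
(w^a)^{p^{k-i}}=(g^a)^l .
\]
If $i<k$, then $p$ does not divide $l$. The image of the right hand side in $\bar H$ then has order divisible by $p$, so $p^{k-i}$ divides $|\bar H|$. In either case $p^k$ divides $a|\bar H|$, and so $k$ is bounded.

Proposition~\ref{prop:roots} now gives $\hd_\IQ(H/\langle g\rangle)\le d-1$. This bound does not depend on $H$, and homology commutes with directed unions. Therefore $\hd_\IQ(N_g)\le d-1$.

Finally, a group of finite virtual cohomological dimension has bounded torsion, and it has a finite-dimensional model for $\Eu G$ by Lemma~\ref{lem:facts}.
\end{proof}

For example, the corollary applies to $\mathrm{Out}(F_n)$, which is residually finite \cite{grossman} and has finite virtual cohomological dimension \cite{CV}.

\subsection{The remaining case of Burghelea's conjecture}

\begin{cor}
Let $G$ have a finite classifying space of dimension $d$, and suppose that the Burghelea conjecture fails at $g$. Then $d\ge3$, the centralizer $C_g$ is not of type $\FP_{d-1}(\IQ)$, and $g$ has a $p^k$-th root for every prime $p$ and every $k$.
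\end{cor}

\begin{proof}
If $d\le2$, then Proposition~\ref{prop:central} applies to all finitely generated subgroups of $C_g$ containing $g$. Passing to their union gives $\hd_\IQ(N_g)\le1$, which recovers Eckmann's result \cite{eckmann}. So $d\ge3$, and the same proposition shows that $C_g$ is not of type $\FP_{d-1}(\IQ)$.

By Theorem~C there is an element $w\in C_g$ of order $p^k$ modulo $\langle g\rangle$, say $w^{p^k}=g^l$, where we may assume $k\ge1$. As $G$ is torsion-free, $p$ does not divide $l$. If $al+bp^k=1$, then $w^ag^b$ is a $p^k$-th root of $g$.
\end{proof}

We do not know whether the conjecture can fail at such an element.

\end{document}
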